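\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\R{\mathbb R}\def\FF{\mathbb F}
\def\G{\mathbf G}\def\PP{\mathcal P}\def\OO{\mathcal O}
\def\fa{\mathfrak a}\def\fh{\mathfrak h}\def\fu{\mathfrak u}
\def\fs{\mathfrak s}\def\fm{\mathfrak m}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\SL}{SL}
\newcommand{\step}[1]{\medskip\noindent{\bf #1}\ }

\title[Almost every element is generic]{Almost every element of a simple arithmetic group,\\ or of a thin subgroup, is generic}
\author{Claude}
\date{Autonomous unpublished manuscript}

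\begin{document}

\begin{abstract}
Let $\Gamma$ be a finitely generated Zariski dense subgroup of $\G(\Z)$, where $\G(\R)$ is a simple Lie group of any type. We prove that, for every finite generating set, a proper subvariety contains an exponentially small proportion of a large ball in the Cayley graph of $\Gamma$. The same holds for every lattice in a simple Lie group of higher rank. As an application, all but an exponentially small proportion of the matrices in a ball of $\Sp_{2g}(\Z)$ are induced only by pseudo-Anosov mapping classes.
\end{abstract}

\maketitle

\section{Generic elements in lattices and thin groups}

Let $\Gamma$ be an infinite group with a finite symmetric generating set, and let $B_n$ be the ball of radius $n$ about the identity. One expects a typical element to be as non-degenerate as the group allows. In a mapping class group it should be pseudo-Anosov, and in a linear group it should avoid any given proper subvariety. This can be tested by random walks or by counting.

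For random walks the expectation is a theorem, both for mapping class groups \cite{Rivin,Maher} and for Zariski dense subgroups of semisimple groups \cite{Aoun,LM,BB}.

For counting, call $Z\subset\Gamma$ \emph{exponentially negligible} if $|Z\cap B_n|\leqslant Ce^{-\varepsilon n}|B_n|$ for some $C,\varepsilon>0$. Cumplido and Wiest \cite{CW} showed that pseudo-Anosovs fill a definite proportion of large balls, for every generating set. Choi \cite{Choi1,Choi2} proved that the proportion tends to one. Ding and Yang \cite{DY} proved that the complement is exponentially negligible, as part of a theorem on acylindrically hyperbolic groups. For linear representations of hyperbolic groups see \cite{CS}. These results all rest on negative curvature, which is absent from lattices of higher rank. Some hypothesis must replace it: the subgroup $F_3$ has positive density in $F_2\times F_3$ with the standard generators (see \cite{GTT}, and \cite{SY} for products of lattices). We show that simplicity suffices.

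\begin{corollary}\label{C:main}
Let $\Gamma$ be a lattice in a connected simple Lie group with trivial centre and real rank at least two. For every finite generating set, every subset of $\Gamma$ which is not Zariski dense is exponentially negligible.
\end{corollary}

This follows from our main result, in which $\Gamma$ is allowed to be thin, that is, of infinite index in the arithmetic group.

\begin{theorem}[Subvarieties are exponentially negligible]\label{T:main}
Let $\G\subset\SL_d$ be a connected $\Q$-group whose Lie algebra is simple over $\Q$. Suppose that this Lie algebra is also simple over $\R$, or that $\G$ is anisotropic over $\Q$. Let $\Gamma\subset\G(\Z)$ be a finitely generated Zariski dense subgroup, with any finite symmetric generating set. For every $D$ there are $C,\varepsilon>0$ such that
$$
|\{g\in B_n \mid p(g)=0\}|\ \leqslant\ Ce^{-\varepsilon n}\,|B_n|
$$
for all $n$ and all complex polynomials $p$ of degree at most $D$ which do not vanish identically on $\G$.
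\end{theorem}

Section \ref{S:pA} applies this to pseudo-Anosovs.

The proof cuts geodesic words lying on a subvariety into pieces, and reassembles them with generic elements inserted at the cuts. If the cuts can be recovered from the product, we have produced more elements than a ball contains. Insertion arguments of this kind are used in \cite{Choi1,DY}. In higher rank the difficulty is that a cut can slide inside a flat. We show that, for a suitably chosen word, it can slide in at most one direction, and that the resulting loss is outweighed by the gain from additional cuts.

Lemma \ref{L:align} follows Abels--Margulis--Soifer \cite{AMS} and Quint \cite{Quint}. The passage from subvarieties to subgroups follows Larsen--Pink \cite{LP} and Hrushovski \cite{Hr}. The covering argument in Lemma \ref{L:greedy} is of a kind used in algorithmic statistics \cite{VV}, and the last step of Proposition \ref{P:select} is coarse differentiation \cite{EFW}. Our constants are not effective.

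\section{Proofs}\label{S:Proofs}

\noindent{\bf Proof of Theorem \ref{T:main}.}
Write $G=\G(\R)$, and let $S_n$ be the sphere of radius $n$. The growth rate $h$ of $\Gamma$ is positive, and $|S_n|\geqslant e^{hn}$ by submultiplicativity. Let $\PP_D$ be the space of real polynomial functions of degree at most $D$ on $\G$, with some norm. By linear algebra it suffices to treat rational polynomials. Almost all of the work goes into the following weaker estimate.

\begin{proposition}\label{P:weak}
For every $D$ there is $c>0$ such that, for large $n$, every nonzero $p\in\PP_D$ has at most $\exp\big(hn-e^{(\log n)^c}\big)$ zeros in $B_n$.
\end{proposition}

\step{Aligned products.}
Fix a Cartan decomposition $G=\mathcal K\exp(\fa^+)\mathcal K$, defined over the real algebraic numbers, with Cartan projection $\kappa$. Let $\Delta$ be the set of simple restricted roots, $U^\pm$ the corresponding maximal unipotent subgroups, $w_0$ the longest element of the Weyl group, and $\iota=-w_0$. For $\alpha\in\Delta$ let $\fu_\alpha$ be the nilradical of the corresponding maximal parabolic subalgebra. Let $V_\alpha$ be the irreducible representation generated by the top exterior power $\R e_\alpha$ of $\fu_\alpha$. Its highest weight $\chi_\alpha$ is a positive multiple of the fundamental weight, $\R e_\alpha$ is the space of $\fu_\alpha$-fixed vectors, and $V_\alpha^*\cong V_{\iota\alpha}$. With the usual Euclidean norms,
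$$
\omega_\alpha(g):=\chi_\alpha(\kappa(g))=\log\|g\|_{V_\alpha},
$$
and the ratio of the two largest singular values of $g$ on $V_\alpha$ is $e^{\alpha(\kappa(g))}$. A product $uw$ is \emph{$r$-aligned} if $\omega_\alpha(uw)\geqslant\omega_\alpha(u)+\omega_\alpha(w)-r$ for all $\alpha$.

\begin{lemma}\label{L:align}
\begin{enumerate}
\item[(a)] Let $uw=p\exp(a)q$ be $r$-aligned, where $r\geqslant1$, $a\in\fa^+$ and $\|p\|,\|q\|\leqslant e^r$. Then $u=p\exp(\kappa(u))b$ and $w=b'\exp(\kappa(w))q$ with $\|b\|,\|b'\|\leqslant e^{O(r)}$. In particular an element of $\Gamma$ has boundedly many $O(1)$-aligned factorisations $uw$ in $\Gamma$ with $\kappa(u)$ in a given unit ball.
\item[(b)] There is a finite set $\Phi\subset\Gamma$ such that for all $u,w\in G$ some $\varphi\in\Phi$ satisfies $\kappa(u\varphi w)=\kappa(u)+\kappa(w)+O(1)$. We may require in addition that a given nonzero matrix coefficient of $\Ad$ does not vanish at $\varphi$.
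\item[(c)] $|B_n|\leqslant n^{O(1)}e^{hn}$ for $n\geqslant2$.
\item[(d)] Let $A\subset B_\ell$, and let $x\in G$ have norm $e^{O(\ell)}$. If every element of $\PP_D$ vanishing on $A$ vanishes at $x$, then $|p(x)|\leqslant e^{O(\ell)}\max_A|p|$ for all $p\in\PP_D$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We may assume $p=q=1$. Write $u=\exp(b)\bar n^{-1}k$ with $b\in\fa$, $\bar n\in U^-$, $k\in\mathcal K$. Then $kw=\bar n\exp(a-b)$, so
$$
\chi_\alpha(b)\leqslant\omega_\alpha(u),\qquad \chi_\alpha(a-b)+\log\|\bar ne_\alpha\|\leqslant\omega_\alpha(w),
$$
where $\|\bar ne_\alpha\|\geqslant\|e_\alpha\|=1$. Alignment forces $b=\kappa(u)+O(r)$ and $\|\bar ne_\alpha\|\leqslant e^{O(r)}$. The map $\bar n\mapsto(\bar ne_\alpha)_\alpha$ is a closed embedding, so $\|\bar n\|\leqslant e^{O(r)}$. This gives the formula for $u$, hence that for $w$. The last claim follows from discreteness.

(b) Take $D_0$ large. By Zariski density, $\max_\Phi|p|$ is a norm on $\PP_{D_0}$ for some finite $\Phi$. Write $u=k_1\exp(\kappa(u))k_2$ and $w=k_3\exp(\kappa(w))k_4$. Apply this to the product of $\prod_\alpha\langle e_\alpha,k_2\varphi k_3e_\alpha\rangle$ and the given coefficient, normalised. The norm of that product is bounded below by compactness.

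(c) By (a) and (b), $|B_n|^k\leqslant n^{O(k)}|B_{k(n+O(1))}|$. Let $k\to\infty$.

(d) Evaluation at $x$ is a linear combination of evaluations at points of $A$. These are integer vectors of size $e^{O(\ell)}$, so Cramer's rule bounds the coefficients.
\end{proof}

\step{Random words.}
Let $K(x|y)$ denote Kolmogorov complexity, measured with natural logarithms. We need three facts \cite{LV}. At most $O(e^k)$ objects $x$ have $K(x|y)\leqslant k$. The elements of a finite set $A$ which can be enumerated from $y$ have $K(x|y)\leqslant\log|A|+O(1)$. Finally, $K(x,y)=K(x)+K(y|x)+O(\log K(x,y))$. Varieties are described by their equations, and real algebraic numbers count as finite objects.

We work in an ultrapower. Thus numbers, finite sets and group elements are sequences modulo a fixed non-principal ultrafilter. Degrees of polynomials and constants in $O(\cdot)$ are always standard, that is, constant along the sequence. An estimate which holds for each member of such a finite set holds uniformly, as one sees by taking the worst member.

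For infinite $n$, a number $x$ is
\begin{itemize}
\item \emph{$n$-small} if $|x|\leqslant\exp((\log n)^{o(1)})$;
\item \emph{$n$-tiny} if $|x|\leqslant1/\log^{(k)}n$ for some standard $k$, where $\log^{(k)}$ is the iterated logarithm.
\end{itemize}
Both classes are closed under sums, products and square roots. An $n$-small number is $\ell$-small for all sufficiently large $n$-small $\ell$. We omit $n$ when it is the length of the word under discussion.

A \emph{word} is an element $g\in\Gamma$ of infinite length $n$, spelled by its lexicographically first geodesic. Its \emph{pieces} are the subwords $g[s,t]$, for times $0\leqslant s\leqslant t\leqslant n$. A property holds for \emph{typical} pieces of a given length if it holds outside a set of $o(n)$ starting times. The \emph{deficiency} of $g$ given $z$ is $hn-K(g|z)$. It is at least $-O(\log n)$ by Lemma \ref{L:align}(c). If it is small, $g$ is \emph{random given $z$}, or simply \emph{random} if $z$ is empty.

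The rationals of $n$-small complexity form a field, which is algebraically closed in the ultrapower of $\Q$. Let $X(g)\subset\G$ be the Zariski closure of $g$ over this field. It is absolutely irreducible, and has positive dimension if $g$ is random.

\begin{lemma}\label{L:greedy}
Let $v\in B_m$ and $E\geqslant\log m$, with $K(v|z)\geqslant hm-E$. Let $J\subset\PP_D$ be a rational subspace with $K(J)\leqslant E$. If a rational $p\in\PP_D\smallsetminus J$ with $K(p|z)\leqslant E$ vanishes at $v$, then so does a rational $p'\in\PP_D\smallsetminus J$ with $K(p')=O(E)$.
\end{lemma}

\begin{proof}
Let $M$ be a power of $2$ close to $e^{hm-CE}$, for a large constant $C$. As long as some rational element of $\PP_D\smallsetminus J$ vanishes at $M$ or more remaining points of $B_m$, take the first such element and remove these points. There are $e^{O(E)}$ steps, so the polynomials used have complexity $O(E)$. If $v$ were never removed, it would be one of fewer than $M$ remaining zeros of $p$. This would give $K(v|z)\leqslant\log M+O(E)<hm-E$.
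\end{proof}

In particular:
\begin{equation}\tag{$*$}
\parbox{0.85\textwidth}{if $v$ is random given $z$, then a polynomial which vanishes at $v$ and has small complexity given $z$ vanishes on $X(v)$.}
\end{equation}

Now let $g$ have deficiency at most $E$ given $z$, where $E\geqslant\log n$ is small. Describing $g$ by its parts, and using Lemma \ref{L:align}(c), we get the following.
\begin{enumerate}
\item[(A)] If $g=avb$ is cut into pieces, then $v$ has deficiency $O(E)$ given $(z,a,b)$. So if $E$ and $K(X(g))$ are $|v|$-small, $(*)$ gives $aX(v)b\subset X(g)$. Applying $(*)$ to one piece at a time, we likewise get $aX(v)X(v')b\subset X(g)$ if $g=avv'b$ with $|v'|=|v|$.
\item[(B)] If $g=ab$ is cut into two pieces and $K(x|a),K(x|b)\leqslant E$, then $K(x)=O(E)$. Indeed $K(g)\leqslant K(x)+K(a|x)+K(b|x)+O(E)\leqslant K(a)+K(b)-K(x)+O(E)$.
\item[(C)] For infinite $m\leqslant\sqrt n$, the pieces of length $m$ have mean deficiency $O(\log m)$, given $z$ and the part of $g$ before them. So typically this deficiency is at most $\log^2m$. The same holds with ``after'' in place of ``before''.
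\end{enumerate}

We say that an algebraic object \emph{has height $O(\ell)$} if it is defined over the real closure of the field of rationals with numerator and denominator $e^{O(\ell)}$. Nonzero elements of this real closure have absolute value between $e^{-O(\ell)}$ and $e^{O(\ell)}$. It therefore embeds in the (real closed) residue field of any convex subring $\OO\ni e^\ell$ of the ultrapower of $\R$. Reduction of an object of height $O(\ell)$ is just extension of scalars.

For a word $v$ of length $\ell$, the rational polynomials of a given degree vanishing on $X(v)\cap B_\ell$ form a space of small complexity, so they vanish on $X(v)$. Thus $X(v)\cap B_\ell$ is Zariski dense in $X(v)$, and $X(v)$ has height $O(\ell)$.

For a subgroup $H$ put $H_t=g[0,t]^{-1}Hg[0,t]$. We transport other objects along $g$ in the same way. If $X(g)=Hg$, a piece $v=g[s,t]$ is \emph{full} if $X(v)=H_sv$. A random word is \emph{homogeneous} if $X(g)=Hg$ for a connected $H\neq\G$, and typical pieces of every sufficiently large small length are full. A class of words, possibly with extra data, is \emph{hereditary} if it contains typical pieces of each member, of every sufficiently large small length.

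\begin{lemma}\label{L:homog}
In a nonempty hereditary class of random words with $X(g)\neq\G$, a word minimising $\dim X(g)$ is homogeneous, and all its sufficiently long pieces which lie in the class are full. For any homogeneous word, every coset $Hg[0,t]$ has small complexity, and $K(H_t)=O(\log^2n)$ for typical $t$.
\end{lemma}

\begin{proof}
By (A) and minimality, $aX(v)b=X(g)$ for those pieces. Take two adjacent ones, $g=avv'b$. Then $a\gamma X(v')b=X(g)$ for all $\gamma\in X(v)$. So the left stabiliser $H$ of $X(g)$ contains $aX(v)v^{-1}a^{-1}$, which has the dimension of $X(g)$. Hence $X(g)=Hg$.

Given $X(g)$, the coset $Hg[0,t]$ is computable from $g[0,t]$ and from $g[t,n]$. By (B) its complexity is at most some small $E$. Let $E$ be $\ell$-small, and let $v$ be a full piece of length $\ell$. The equations of $X(v)$ of a suitable fixed degree form the only space of their dimension which has complexity $O(E)$ and vanishes at $v$. Searching for it gives $K(X(v)|v)=O(\log\ell)$. For typical $t$, the group $H_t$ is thus described with $O(\log\ell)$ bits from either $g[t-\ell,t]$ or $g[t,t+\ell]$. Apply (C) and (B) to $g[t-\ell,t+\ell]$.
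\end{proof}

\begin{lemma}\label{L:mix}
Let $v$ have length $\ell$ and be random given $z$. Suppose $X(v)\supset Lv$ for a connected group $L$. Let $B,B'$ be Euclidean subquotients of a fixed representation of $\G$, such that $X(v)$ carries $B'$ to $B$ and $L$ acts irreducibly on $B$ over the reals. Suppose that these data have height $O(\ell)$ and small complexity. Then for all linear maps $a,b$ of small complexity given $z$,
$$
\|a\circ v|_{B'}\circ b\|\geqslant e^{-O(\ell)}\|a\|\,\|b\|.
$$
\end{lemma}

\begin{proof}
Let $\phi$ and $\xi$ be unit top singular vectors of $a$ and $b$, so that $\|a\gamma b\|\geqslant\|a\|\,\|b\|\,|\phi(\gamma\xi)|$. Irreducibility persists in the residue field, so $|\phi(x\xi)|\geqslant e^{-O(\ell)}$ for some $x\in Lv$ of norm $e^{O(\ell)}$. Let $A$ be the set of $\gamma\in X(v)\cap B_\ell$ with $\|a\gamma b\|<2^{-C\ell}\|a\|\,\|b\|$. For large $C$, Lemma \ref{L:align}(d) gives a polynomial vanishing on $A$ but not on $X(v)$. The first such rational polynomial has small complexity given $z$. So $v\notin A$ by $(*)$.
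\end{proof}

\step{Choosing a counterexample.}
Suppose from now on that Proposition \ref{P:weak} fails. Then some rational $p\neq0$ has a zero $g$ which is random given $p$, so $X(g)\neq\G$ by $(*)$. Such words form a hereditary class by (A). Hence homogeneous words exist.

The \emph{core} of a connected group $H$ is the last term of its derived series. The Lie algebras of $H$ and of its core have the same largest semisimple quotient $\fs$. Choose a Cartan involution of $\fs_\R$, once and for all, as a semialgebraic function of the Lie algebra of the core. A piece $g[s,t]$ maps $\fs_t$ to $\fs_s$, so it has a Cartan projection. We call the values of the simple roots on this projection the \emph{gaps} of the piece. The simple roots are labelled by transport along $g$.

Consider pairs $(g,H)$ with $g$ random, $H\neq\G$ connected, and $Hg$ of small complexity. Let $s_0$ be the least dimension of the core of such an $H$, and let $\mathcal C$ be the class of pairs attaining it. We also need a class which survives passage to much shorter pieces. Let $\mathcal D$ consist of the triples $(g,H,\psi)$ such that
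\begin{itemize}
\item $H\neq1,\G$ is connected with core of dimension $s_0$, and $H_0,H_n$ have small complexity;
\item $\psi$ is a linear isomorphism from $\mathfrak n(\fh)/\fh$ to some $\Q^r$, where $\mathfrak n$ denotes the normaliser;
\item $g$ is random given $\psi_0$, and is random given $\psi_n$, where $\psi_t=\psi\circ\Ad g[0,t]$.
\end{itemize}
Since $H$ acts trivially on $\mathfrak n(\fh)/\fh$, a pair in $\mathcal C$ gives a triple in $\mathcal D$, with $\psi_0$ and $\psi_n$ of small complexity. By (A) and (B), both classes contain all sufficiently long pieces of their members. Precisely, it suffices that $\log n$ and the deficiencies and complexities in the definition be small for the length of the piece.

\begin{lemma}\label{L:core}
Let $(g,H,\psi)\in\mathcal D$.
\begin{enumerate}
\item[(a)] If $g$ is homogeneous with $X(g)=H'g$, then $H'$ and $H$ have the same core.
\item[(b)] Let $\ell\leqslant n$ be a sufficient length in the sense just stated. Then every gap $\gamma$ satisfies $\gamma(g[r,t])=\gamma(g[r,s])+\gamma(g[s,t])+O(\ell)$ for all $r\leqslant s\leqslant t$.
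\end{enumerate}
\end{lemma}

\begin{proof}
(a) All of $X(g)$ conjugates $H_n$ to $H$, so $H'$ normalises $H$. Let $\fm$ be the largest semisimple quotient of $(\fh'+\fh)/\fh$. We show that $\fm=0$. The core of $H'$ then lies in that of $H$, and they are equal by minimality of $s_0$.

Choose $v=g[s,t]$ with $t-s\geqslant n/2$, beginning and ending with full pieces of a large small length $\ell$. As quotients of $\fh'_s$ and $\fh'_t$, the algebras $\fm_s,\fm_t$ and their real simple factors have height $O(\ell)$. Fix one factor. On it, $\psi_s$ and $\psi_t$ induce linear maps $a_s$ and $a_t=a_s\Ad v$ into a subquotient of $\R^r$. The first full piece is random given $\psi_0$ and the rest of $g$. The last is random given $\psi_n$ and the rest of $g$. So Lemma \ref{L:mix} yields
$$
\|a_t\|\geqslant e^{-O(\ell)}\|a_s\|\,\|\Ad v\|,\qquad \|a_s\|\geqslant e^{-O(\ell)}\|a_t\|\,\|\Ad v^{-1}\|.
$$
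As the Killing form is preserved, $\Ad v\colon\fm_t\to\fm_s$ has norm $e^{O(\ell)}$. It also respects the integral lattices, so it has small complexity. Apply $(*)$ to a full piece inside $v$ whose length is small, but so large that this complexity is small for it. We find that $H'$ acts trivially on $\fm$, so $\fm=0$.

(b) Let $v=g[s,s+\ell]$. The pieces $v'$ of $v=av'b$ which lie in $\mathcal D$ and satisfy $aX(v')b\subset X(v)$ form a hereditary class. One of them is homogeneous. By (a), the core $L$ of $H_s$ has height $O(\ell)$, and $Lv\subset X(v)$. Apply Lemma \ref{L:mix} to $g[r,s]\,v\,g[s+\ell,t]$ in the representations $V_\alpha$ of $\fs_\R$. If $t<s+\ell$, the height bound alone suffices.
\end{proof}

By Borel--Tits \cite{BT}, $H$ lies in a canonical rational parabolic subgroup $P$ whose unipotent radical contains that of $H$. The image of $H$ in the Levi quotient of $P$ is reductive. Let $I\subset\Delta$ be the set of simple roots of this Levi quotient. Call $\alpha\in I$ \emph{special} if the image of $\fh_\R$ contains the simple factor to which $\alpha$ belongs. If $P=\G$ there are no special roots, because the largest ideal contained in $\fh$ is rational. If $P\neq\G$, then $\G$ is isotropic, so by hypothesis the root system of $G$ is irreducible.

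Each $P_t$ is conjugate to the standard parabolic by an element of $\mathcal K$. So a piece $v=g[s,t]$ has a Cartan projection $\mu(v)\in\fa$ in the Levi quotient, which is dominant for $I$. Let $Y_{\alpha,t}\subset V_\alpha$ be the space of vectors fixed by the unipotent radical of $P_t$. Then
$$
y_\alpha(v):=\chi_\alpha(\mu(v))=\log\|v\colon Y_{\alpha,t}\to Y_{\alpha,s}\|.
$$

\begin{proposition}\label{P:select}
There are a homogeneous word $g$ and a small $\ell$ such that:
\begin{enumerate}
\item[(a)] all pieces of length $\ell$ are full, so all $H_t$ and $P_t$ have height $O(\ell)$;
\item[(b)] for special $\alpha$, the function $\alpha\circ\mu$ is additive on adjacent pieces up to a small error, and if $\alpha(\mu(g))/n$ is tiny then $\alpha\circ\mu$ is small on all pieces;
\item[(c)] there are a tiny $\epsilon$ and $\log n\leqslant m\leqslant n^{o(1)}$ such that all but $\epsilon n$ pieces $v$ of length $m$ satisfy $\|\kappa(v)/m-\kappa(g)/n\|\leqslant\epsilon$ and $\|\mu(v)/m-\mu(g)/n\|\leqslant\epsilon$.
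\end{enumerate}
\end{proposition}

\begin{proof}
Choose a pair in $\mathcal C$ for which the number $q$ of gaps with $\gamma(g)/n$ tiny is maximal. Say these ratios are at most $\delta=1/\log^{(k)}n$. Keep this $\delta$ fixed, and consider the following property of a word $v$:
\begin{equation}\label{E:gap}
\text{$q$ of the gaps of $v$ are at most $\delta^c|v|$ plus a $|v|$-small number, for some standard $c>0$.}
\end{equation}
Gaps are nonnegative. By Lemma \ref{L:core}(b) and Markov's inequality, \eqref{E:gap} passes from a member $v$ of $\mathcal D$ to its typical pieces of any sufficient length $m\leqslant\sqrt{|v|}$.

By Lemma \ref{L:homog} there is a homogeneous word in $\mathcal C$ satisfying \eqref{E:gap}, of length $n'\leqslant n$. By that lemma and (C), a typical piece of length $\sqrt{n'}$ lies in $\mathcal D$, with deficiencies and complexities $O(\log^2n')$. For this piece the length $m=\exp\exp((\log^{(3)}n')^2)$ is sufficient. So the members of $\mathcal D$ of length at most $m$ satisfying \eqref{E:gap} form a nonempty hereditary class. It contains a homogeneous word. By Lemma \ref{L:core}(a) this word lies in $\mathcal C$, with the same gaps.

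Two such steps reduce the length below $\log n'$. After a standard number of steps it is below $\log(1/\delta)$, and then \eqref{E:gap} says that $q$ gaps are small.

The pairs in $\mathcal C$ with $q$ small gaps form a class containing all sufficiently long pieces of its members. For each member, the other ratios $\gamma(g)/|g|$ are not tiny, by maximality of $q$. Take a member $g$ minimising $\dim X(g)$, with $X(g)=Hg$, and call its length $n$. Lemma \ref{L:homog} gives (a). By (a), for special $\alpha$ the function $\alpha\circ\mu$ differs from a gap by $O(\ell)$. This gives (b).

For (c), put $m_i=\exp\big(\sqrt{\log n}\,(\log\log n)^i\big)$ for $i\leqslant\sqrt{\log\log n}$. Let $f$ run over the nonnegative subadditive functions $\omega_\alpha(v)$ and $y_\alpha(v)+C|v|$. Let $Q_i$ be the mean of $\sum_f(f(v)/m_i)^2$ over the pieces of length $m_i$. For a piece $u$ of length $m_{i+1}$, the ratio $f(u)/|u|$ is at most the mean of $f(v)/|v|$ over its pieces of length $m_i$, up to a tiny error. Hence the mean over $u$ and $v$ of $\sum_f(f(v)/|v|-f(u)/|u|)^2$ is at most $Q_i-Q_{i+1}$ plus a tiny error. The $Q_i$ are bounded, so this mean is tiny for some $i$, and some $u$ satisfies (c). The words ``small'' and ``tiny'' mean the same for $u$ as for $g$, and $u$ is again a minimising member of our class. Replace $g$ by $u$.
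\end{proof}

\step{Cutting and gluing.}
Fix $g$, $H$ and $P$ as in Proposition \ref{P:select}. For each maximal rational parabolic subgroup containing $P$, take the character of the top exterior power of its nilradical. Let $\Xi$ be the set of these characters. By the height bound, $\chi(\mu(v))$ is small for all $\chi\in\Xi$ and all pieces $v$.

For a piece $v=g[s,t]$, when $P\ne\G$, let $q_\alpha(v)$ be the logarithm of the norm of $v\colon V_\alpha/Y_{\alpha,t}\to V_\alpha/Y_{\alpha,s}$. Put
$$
d_\alpha(v)=\begin{cases}
\omega_\alpha(v)-q_\alpha(v)&\text{if }\alpha\notin I,\\
\min\{\omega_\alpha(v)-q_\alpha(v),\ \alpha(\mu(v))\}&\text{if $\alpha$ is special,}\\
0&\text{otherwise.}
\end{cases}
$$
These definitions apply also to $v^{-1}$. Let $r_\alpha(v)=\min\{d_\alpha(v),d_{\iota\alpha}(v^{-1})\}$, and let $\vol(v)$ be the volume of
\begin{equation}\label{E:body}
\{x\in\fa \ \mid\ |\alpha(x)|\leqslant1+r_\alpha(v)\text{ for }\alpha\in\Delta,\quad |\chi(x)|,|\chi(\iota x)|\leqslant1\text{ for }\chi\in\Xi\}.
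\end{equation}
This convex body will bound the amount by which a cut can slide.

\begin{proposition}\label{P:glue}
For $n^{1/4}\leqslant k\leqslant n$, the sum of $\prod_i\vol(v_i)^{-1}$ over all subdivisions $g=v_1\cdots v_k$ into pieces is at most $n^{o(k)}$.
\end{proposition}

We need two lemmas. The first supplies generic elements which use their length almost optimally.

\begin{lemma}\label{L:F}
Let $\ell$ be infinite and $E$ be $\ell$-small. For each $D$ there is $F\subset B_\ell$ with $|F|\geqslant e^{h\ell}\ell^{-O(1)}$, such that every nonzero $p\in\PP_D$ has at most $e^{-E}|F|$ zeros in $F$.
\end{lemma}

\begin{proof}
Let $r=\dim\G$ and $m=\lfloor\ell/r\rfloor-C$. At least half of the tuples $(v_1,\dots,v_r)\in S_m^r$ have complexity at least $hmr-O(1)$. By $(*)$, the Zariski closure of such a tuple over the rationals of small complexity is $\prod X(v_i)$. Take a nonzero rational tangent vector to $X(v_i)$ at $v_i$. Using Lemma \ref{L:align}(b) from right to left, choose $\varphi_i\in\Phi$ so that $f=v_1\varphi_1v_2\cdots\varphi_{r-1}v_r$ is aligned at each step, and so that the tangent vectors become linearly independent at $f$. This is possible because $\Ad$ is irreducible over $\Q$. The product map on $\prod X(v_i)$ is then dominant, so $f$ satisfies no equation of small complexity. By Lemma \ref{L:align}(a) we obtain $e^{h\ell}\ell^{-O(1)}$ distinct elements $f\in B_\ell$. They all survive the removal process of Lemma \ref{L:greedy} with $J=0$ and $M\approx\exp(h\ell-E-\log^2\ell)$. Let $F$ be the set of survivors.
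\end{proof}

Let $E\geqslant\log n$ be a small bound for the complexities of the cosets $Hg[0,t]$. Increase the small number $\ell$ so that $E$ is $\ell$-small. Call $g'\in S_n\cap Hg$ \emph{admissible} if all cosets $Hg'[0,t]$ have complexity at most $E$, and the corresponding conjugates of $H$ obey the same height bound as for $g$. The definitions above apply to pieces of admissible words.

Take $D$ so large that $H$ is cut out by elements of $\PP_D$. For a coset $\sigma=H\gamma$ with $\gamma\in\Gamma$, let $c_\sigma$ be a primitive integral Pl\"ucker vector of the space of equations of $\gamma^{-1}H\gamma$. The stabiliser of its line is $\gamma^{-1}H\gamma$. This connected group has Zariski dense intersection with $\Gamma$, which acts on the line by $\pm1$. So it fixes $c_\sigma$.

For all pairs of cosets $\sigma=H\gamma$, $\sigma'=H\gamma'$ of complexity at most $E$, put into a list $\Psi$ the vector $\gamma'^{-1}\gamma c_\sigma$ and orthonormal bases of the spaces $Y_\alpha$ belonging to $\gamma'^{-1}P\gamma'$. Fix a large constant $C_1$. For $w\in B_{n^2}$ let $\Psi(w)$ be the union of the sets $w_+^{-1}\Psi$, over all $C_1$-aligned factorisations $w=w_-w_+$ in $\Gamma$. By Lemma \ref{L:align}(a), $|\Psi(w)|\leqslant e^{O(E)}$.

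Let $u,w\in\Gamma$, with chosen decompositions $u=k_1\exp(\kappa(u))k_2$ and $w=k_3\exp(\kappa(w))k_4$. Put $\theta(y)=\prod_\alpha\langle e_\alpha,k_2yk_3e_\alpha\rangle$. Where $\theta(y)\neq0$ we have $k_2yk_3=T\,\nu(y)$, with $T$ in the lower minimal parabolic and $\nu(y)\in U^+$ depending regularly on $y$. Let $\OO\ni e^\ell$ be a convex subring, and write $\asymp$, $\lesssim$ for comparison up to its units. If $y\in\G(\OO)$ and $\theta(y)$ is a unit, then
\begin{equation}\label{E:cartan}
uyw=p\exp(\kappa(u)+\kappa(w))\,q,
\end{equation}
where $p=k_1\exp(\kappa(u))T\exp(-\kappa(u))$ and $q=\exp(-\kappa(w))\nu(y)\exp(\kappa(w))k_4$ lie in $\G(\OO)$. Let $\tilde w$ be the right factor of an $r$-aligned factorisation of $uyw$, with $e^r\in\OO$. Lemma \ref{L:align}(a) gives, for every vector $\xi$ in a fixed representation,
\begin{equation}\label{E:norm}
\|\tilde w\xi\|\asymp\big\|\exp(\kappa(\tilde w)-\kappa(w))\,\nu(y)\,k_3^{-1}w\xi\big\|.
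\end{equation}

Consider the coordinates, in a weight basis, of $\nu(y)k_3^{-1}w\xi$ and of $Z\nu(y)k_3^{-1}w\xi$. Here $\xi\in\Psi(w)$, and $Z$ runs over bases of the simple root spaces. After multiplication by a fixed power of $\theta$ these are polynomials in $y$. Call $y\in B_{2\ell}$ \emph{generic for $(u,w)$} if each of these polynomials $p$, and $p=\theta$, satisfies $|p(y)|\geqslant e^{-C_2\ell}\|p\|$, where $C_2$ is a large constant. Each coordinate is then $\gtrsim$ the value it takes when $\nu(y)$ is replaced by any element of $U^+(\OO)$.

\begin{lemma}\label{L:pin}
Let $R=uyw=u'y'w'$, with $y$ generic for $(u,w)$ and $y'$ generic for $(u',w')$. Put $x=\kappa(w)-\kappa(w')$. Suppose that $w=vw_+$, where $v$ is a piece of an admissible word or the inverse of one, and that $w_+$ is a $C_1$-aligned right factor of both $w$ and $w'$. Then $\chi(x)\leqslant O(\ell)$ for all $\chi\in\Xi$, and
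$$
\alpha(x)\leqslant O(\ell+d_\alpha(v))\qquad\text{for all $\alpha\in\Delta$ with }\alpha(x)\leqslant\alpha(\kappa(v))+O(1).
$$
\end{lemma}

\begin{proof}
Use indices $s$ and $t$ for objects at the beginning and end of $v$.

First let $\OO$ consist of the numbers of size at most $e^{O(\ell)}$. Let $\xi\in V_\alpha$ belong to $w_+^{-1}\Psi$. The $U^+$-translates of the $e_\alpha$-coordinate span $V_\alpha^*$. So genericity gives $\|R\xi\|\asymp e^{\omega_\alpha(u)}\|w\xi\|$, and likewise with primes. Hence $\|w\xi\|\asymp e^{\chi_\alpha(x)}\|w'\xi\|$ by \eqref{E:cartan}. Put $\tilde v=w'w_+^{-1}\in\Gamma$, and define $\mu(\tilde v)$ using $P_t$ and $\tilde vP_t\tilde v^{-1}$. Letting $w_+\xi$ run over the bases of the $Y_{\alpha,t}$, we get
$$
\mu(v)-\mu(\tilde v)=x+O(\ell).
$$
Since $\mu(\tilde v)$ is dominant for $I$, we have $\alpha(x)\leqslant\alpha(\mu(v))+O(\ell)$ for $\alpha\in I$. For $\chi\in\Xi$, the element $\tilde v$ stretches an integer vector of norm $e^{O(\ell)}$ by $e^{\chi(\mu(\tilde v))}$. The image is a nonzero integer vector, so $\chi(\mu(\tilde v))\geqslant-O(\ell)$. Also $\chi(\mu(v))=O(\ell)$. Thus $\chi(x)\leqslant O(\ell)$.

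Now suppose that $\alpha(x)/\ell$ is positive and infinite. Let $\OO$ consist of the numbers of size at most $e^{o(\alpha(x))}$. Let $c$ be the Pl\"ucker vector of $H_s$. Then $\xi=w^{-1}c$ lies in $w_+^{-1}\Psi$. With $q$ as in \eqref{E:cartan}, a basis vector $Z$ of the root space of $\alpha$, and a standard integer $j$, put
$$
\gamma=q^{-1}\exp(-\kappa(w'))\exp(jZ)\exp(\kappa(w'))\,q.
$$
Both $\gamma$ and $w'\gamma w'^{-1}$ lie in $\G(\OO)$, the latter by Lemma \ref{L:align}(a). So $R\gamma=u'y_jw'$, where $y_j=y'w'\gamma w'^{-1}\in\G(\OO)$. Let $\theta'$ belong to $(u',w')$. Then $\theta'(y_j)$ is a polynomial in $j$ over $\OO$ with unit constant term, so it is a unit for all but finitely many standard $j$. For those $j$, apply \eqref{E:norm} to the right factor $w\gamma$ of $u'y_jw'$, and to the right factor $w$ of $u'y'w'$. Genericity of $y'$ gives $\|w\gamma\xi\|\lesssim\|w\xi\|\asymp1$. On the other hand,
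$$
\|w\gamma\xi\|\asymp\|\exp(\kappa(w))q\gamma\xi\|=\big\|\exp(je^{\alpha(x)}Z)\,\nu(y)k_3^{-1}c\big\|.
$$
The vector on the right is polynomial in $j$, so its coefficients lie in $\OO$. Hence $Z\nu(y)k_3^{-1}c$ reduces to zero in the residue field. By genericity of $y$, so does $Z\nu k_3^{-1}c$ for every $\nu\in U^+(\OO)$. The $U^+$-conjugates of the root space span $\fu_\alpha$. Thus, over the residue field,
$$
\fu:=\Ad(k_3)\fu_\alpha\subset\fh_s.
$$

The sum of $\fu$ and the nilradical of $P_s$ lies in the nilradical of a minimal parabolic $P'\subset P_s$. The line in $V_\alpha$ fixed by the latter nilradical is killed by $\fu$, so it is spanned by $k_3e_\alpha$. Therefore $k_3e_\alpha\in Y_{\alpha,s}$ over the residue field, and $P'$ normalises $\fu$. If $\alpha\in I$, the image of $\fu$ in the Levi quotient is thus the nilradical of a proper parabolic in the simple factor containing $\alpha$. The image of $\fh_s$ is reductive, so it is stable under a Cartan involution \cite{Mostow}. It then contains an opposite nilradical as well, and hence the whole factor. So $\alpha\notin I$, or $\alpha$ is special.

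Finally, $vw_+$ is aligned and $e^{-\alpha(\kappa(v))}$ reduces to zero. So the operator $v/\|v\|$ on $V_\alpha$ reduces to one whose image is spanned by $k_3e_\alpha$. Hence $e^{q_\alpha(v)-\omega_\alpha(v)}$ reduces to zero, which means that $\alpha(x)=O(\omega_\alpha(v)-q_\alpha(v))$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:glue}]
Let $\Sigma$ be the largest power of $2$ strictly below the sum in question. Let $\mathcal A$ be the set of admissible words whose sum exceeds $\Sigma$. It contains $g$ and can be enumerated from data of small complexity. So $hn-\log|\mathcal A|$ is small. Take $F$ from Lemma \ref{L:F}, with $E^2$ for $E$ and with a large degree.

Fix a standard $\eta>0$. The \emph{colour} of a piece $v$ is the list of integers $\lfloor\log(1+t)/(\eta\log n)\rfloor$, where $t$ runs over the numbers $\alpha(\kappa(v))$, $d_\alpha(v)$ and $d_\alpha(v^{-1})$. There is a standard number of colours. Given a word in $\mathcal A$ and a subdivision into $k$ pieces, sort the pieces by colour, keeping their order within each colour. Call the result $u_1,\dots,u_k$. Put $w_k=u_k$, and from right to left let
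$$
w_i=u_i\,y_i\,w_{i+1},\qquad y_i=\varphi_if_i\varphi_i'.
$$
Here $f_i\in F$, and $\varphi_i',\varphi_i\in\Phi$ are chosen so that $\kappa(w_i)=\kappa(u_i)+\kappa(f_i)+\kappa(w_{i+1})+O(1)$. We allow only those $f_i$ for which $y_i$ is generic for $(u_i,w_{i+1})$ and $y_i^{-1}$ is generic for $(w_{i+1}^{-1},u_i^{-1})$. By Lemma \ref{L:align}(d), the excluded elements lie on $e^{O(E)}$ hypersurfaces of bounded degree. So at least half of $F$ is allowed.

Give each outcome the weight $\prod\vol(u_i)^{-1}$. The total weight is at least $|\mathcal A|\,\Sigma\,(|F|/2)^{k-1}$, and $|w_1|\leqslant n+k(\ell+O(1))$. We claim that the outcomes with a given $w_1$ have total weight at most $n^{O(\eta k)}$, with a constant independent of $\eta$. Lemma \ref{L:align}(c) then gives $\Sigma\leqslant n^{O(\eta k)}$, as required.

Fix the sequence of colours in the original subdivision, at a cost $n^{o(k)}$. The $u_i$ then determine the word and its subdivision. Suppose that the data with index less than $i$ are known, so that $w_i$ is known. By Lemma \ref{L:align}(a), the pair $(u_i,f_i)$ is determined up to boundedly many choices by $\kappa(u_i)$ and $\kappa(f_i)$, rounded to a lattice in $\fa$. The indices at which the colour changes therefore cost $n^{o(k)}$ in all.

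At any other index, specify the rounded $\kappa(f_i)$ and the integers
$$
m_\alpha=\lfloor\log_2(1+\alpha(\kappa(u_{i+1})))\rfloor,\qquad \lfloor2^{-m_\alpha}\alpha(\kappa(u_i))\rfloor.
$$
Since $u_i$ and $u_{i+1}$ have the same colour, there are $n^{O(\eta)}$ possibilities. Compare two outcomes which agree on all of this, marking the second by primes. Put
$$
x=\kappa(w_{i+1})-\kappa(w'_{i+1})=\kappa(u_i')-\kappa(u_i)+O(1).
$$
Then $|\alpha(x)|\leqslant\alpha(\kappa(u_{i+1}))+O(1)$ for all $\alpha$. Write $w_{i+1}=u_{i+1}w_+$. Both $w_+$ and $w'_{i+1}$ are $O(1)$-aligned right factors of $w_i$. By Lemma \ref{L:align}(a), $w'_{i+1}w_+^{-1}$ equals $\exp(\kappa(u_{i+1})-x)$ up to bounded factors on each side, and this exponent lies within $O(1)$ of $\fa^+$. So $w_+$ is a $C_1$-aligned right factor of $w'_{i+1}$.

Lemma \ref{L:pin} therefore applies to $w_i$ with $v=u_{i+1}$. It also applies to $w_i^{-1}$, with $v=u_i'^{-1}$ and $w_+=1$, and with $\iota x+O(1)$ in place of $x$. We may also exchange the two outcomes. All pieces involved have the same colour, so $x$ lies in the body \eqref{E:body} of $u_i$ dilated by $n^{2\eta}$. This leaves $n^{O(\eta)}\vol(u_i)$ possibilities for $(u_i',f_i')$, each of weight at most $n^{O(\eta)}\vol(u_i)^{-1}$. The claim follows.
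\end{proof}

If $P=\G$, all the volumes are bounded, and Proposition \ref{P:glue} with $k=\lfloor\sqrt n\rfloor$ is already a contradiction. So $P\neq\G$, and the root system is irreducible.

\step{The directions in which a cut can slide.}

\begin{lemma}\label{L:regular}
All but $o(n)$ times $t$ have the following property. If $(\omega_\alpha(g)-y_\alpha(g))/n$ is not tiny, then $(\omega_\alpha-q_\alpha)(g[t,s])\leqslant n^{o(1)}$ for all $s\geqslant t$.
\end{lemma}

\begin{proof}
Take $m$ and $\epsilon\geqslant1/m$ from Proposition \ref{P:select}(c), and let $B$ be its exceptional set of starting times. Put $\Lambda=\kappa(g)/n$. Subadditivity gives
$$
\omega_\beta(g[r,s])\leqslant(\chi_\beta(\Lambda)+O(\epsilon))(s-r)+O(m+|B\cap[r,s]|).
$$
Consider the intervals of length at least $m^2$ in which $B$ has density at least $\sqrt\epsilon$, or on which some $\omega_\beta$ is at most $\chi_\beta(\Lambda)-\sqrt\epsilon$ times the length. A disjoint family of these has total length $O(\sqrt\epsilon\,n)$. For the second kind, use $\omega_\beta(g)=n\chi_\beta(\Lambda)$ and the displayed bound on the complementary intervals. By the Vitali covering lemma, a typical $t$ lies in no such interval. Then $\kappa(g[t,s])/(s-t)-\Lambda$ is tiny for all $s\geqslant t+m^2$.

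Write $v=g[t,t+m]$. The nonnegative numbers $\omega_\beta(v)+\omega_\beta(g[t+m,n])-\omega_\beta(g[t,n])$ have mean $O(\epsilon m)$, by telescoping. So for typical $t$ we have in addition that $t\notin B$, that $t\leqslant n-m^3$, and that
\begin{equation}\label{E:incr}
\big(\kappa(g[t,n])-\kappa(g[t+m,n])\big)/m-\Lambda\quad\text{is tiny.}
\end{equation}

Let $j$ be the number of weights of $V_\alpha$, with multiplicity, whose value at $\Lambda$ differs from $\chi_\alpha(\Lambda)$ by a tiny amount. Since $g$ is random, $\|\Lambda\|$ is bounded below, so $j<\dim V_\alpha$. The other weights are smaller by at least some $\delta$ which is not tiny. Let $E_s\subset V_\alpha$ be the span of the top $j$ left singular vectors of $g[t,s]$. For $s\geqslant t+m^2$ the distance from $E_s$ to $E_{s+1}$ is $O(e^{-\delta(s-t)/2})$. So $E_s$ is within $e^{-m^{3/2}}$ of $E_n$.

Suppose $(\omega_\alpha-q_\alpha)(g[t,s])>m^3$. Then $s\geqslant t+m^2$, and the top left singular vector of $g[t,s]$ is within $e^{-m^3}$ of $Y_{\alpha,t}$. So $E_n$ contains a unit vector within $2e^{-m^{3/2}}$ of $Y_{\alpha,t}$. Its preimage under $v$ is stretched by at most $2e^{y_\alpha(v)}$. Estimating the Jacobian of $v$ on $v^{-1}E_n$, we get
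$$
\log\|\textstyle\bigwedge^jg[t,n]\|-\log\|\bigwedge^jg[t+m,n]\|\leqslant y_\alpha(v)+(j-1)\omega_\alpha(v)+O(1).
$$
By \eqref{E:incr} and $t\notin B$, it follows that $(\omega_\alpha(g)-y_\alpha(g))/n$ is tiny.
\end{proof}

Call $t$ \emph{regular} if it has this property both for $g$ and for the reversed path spelling $g^{-1}$. Typical times are regular.

Each $\chi\in\Xi$ is a positive combination of the $\chi_\beta$ for $\beta$ in a subset $O\subset\Delta$, and these subsets partition $\Delta\smallsetminus I$. If the root system is $A_r$ with $r\geqslant4$, the real Lie algebra is $\mathfrak{sl}_{r+1}$ over $\R$, $\mathbb C$ or $\mathbb H$. As the Galois group acts by diagram automorphisms, each $\chi$ is then a multiple of some $\chi_b$ or some $\chi_b+\chi_{r+1-b}$.

\begin{lemma}\label{L:roots}
Let $\mu\neq0$ be dominant for $I$ and annihilated by $\Xi$. Let $\lambda$ be its dominant conjugate. Put $\mu'=w_0w_I\mu$, where $w_I$ is the longest element for $I$, and
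$$
S^+=\{\alpha\mid\chi_\alpha(\mu)=\chi_\alpha(\lambda),\text{ and }\alpha\notin I\text{ or }\alpha(\mu)>0\}.
$$
Define $S^-$ in the same way from $\mu'$ and $\iota I$. If $|S^+\cap S^-|\geqslant2$, then the subspace of $\fa$ annihilated by $\Xi$ and by $\Delta\smallsetminus S^+$ has dimension at most one.
\end{lemma}

\begin{proof}
An element of $\Xi$ is positive on every fundamental coweight, so the conclusion holds whenever $|S^+|\leqslant2$. Let $r=|\Delta|$, and let $T\subset\Delta$ be the support of $\lambda-\mu$. It is disjoint from $S^+$, so we are also done if $|T|\geqslant r-2$.

Making $\mu$ dominant by simple reflections shows that $\mu\in W_T\lambda$, where $W_T$ is the Weyl group of $T$. Each component of $T$ contains a root outside $I$. Also $\chi_\beta(\mu)\leqslant0$ for some $\beta$, so $T\neq\emptyset$. This settles $r\leqslant3$. For $\beta\notin I$ we have
\begin{equation}\label{E:opp}
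\chi_{\iota\beta}(\mu')=-\chi_\beta(\mu).
\end{equation}

Call the elements of $S^+\cap S^-$ \emph{ties}. A tie $\alpha$ satisfies $\alpha(\lambda)=0$. Otherwise $W_{\Delta\smallsetminus\alpha}$ would contain the stabiliser of $\lambda$, and hence $w_0w_I$; but this element makes the highest root negative. So a tie which lies in $I$ is adjacent to $T$. We now go through the types, with the numbering of \cite{Bou}.

\emph{Types $F_4,E_6,E_7,E_8$.} Suppose $|T|\leqslant r-3$. We claim that every $W_T$-conjugate of a fundamental weight $\varpi_\beta$ has positive coefficients in the simple roots, contradicting $\chi_\beta(\mu)\leqslant0$. The lowest conjugate is $w_T\varpi_\beta$. If $\beta$ is the $i$th node of a component $A_m$ of $T$, then $\varpi_\beta-w_T\varpi_\beta$ has coefficient $\min(i,j,m+1-i,m+1-j)$ at the $j$th node. For a component $D_4$ the coefficient is at most $2$, except that it is $4$ when both nodes are central. For $D_5$ it is at most $6$, and at most $2$ if one of the two nodes ends the long arm. In every case this is less than the corresponding coefficient of $\varpi_\beta$ in the tables of \cite{Bou}.

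\emph{Types $B_r,C_r,BC_r$, and $D_r$ with two ties $j<j'\leqslant r-2$.} Use the standard coordinates, and let $j<j'$ be ties. The first $j'$ coordinates of $\mu$ and of $\mu'$ are nonnegative, and the first $j$ are a permutation of $\lambda_1,\dots,\lambda_j$. By \eqref{E:opp}, $[j,j']\subset I$, so this interval misses $T$. Hence $j-1\in T$, and there is $\beta<j$ outside $I$. Now \eqref{E:opp} forces $\mu_1=0$, so $\lambda_j=0$. Then $\mu_i=0$ for $i>j$, contradicting $\alpha_{j'}(\mu)>0$.

\emph{Type $D_4$.} By \eqref{E:opp}, ties lie in $I$. If $|T|=1$, then $T$ has two neighbours, so it is the central node. But $\varpi_2-\alpha_2$ has positive coefficients. So $|T|\geqslant2$.

\emph{Type $D_r$, $r\geqslant5$, remaining cases.} Suppose that $r-1$ and $r$ are ties. They lie in $I$ by \eqref{E:opp}. So $\lambda_{r-1}=\lambda_r=\mu_r=0$, all $\mu_i\geqslant0$, and $\mu_{r-1}>0$. Now $\chi_\beta(\mu)\leqslant0$ forces $\mu_1=0$, whence $T=[1,r-2]$.

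Otherwise, up to symmetry, $r$ and some $j\leqslant r-2$ are ties. Then $\mu$ is obtained from $\lambda$ by permuting the first $j$ and the last $r-j$ coordinates. The inequality $\chi_\beta(\mu)\leqslant0$ forces $j=1$ and makes $\mu$ a multiple of $(1,-1,1,\dots,1)$ if $\beta\leqslant r-2$, or of $(1,0,\dots,0,1)$ if $\beta=r-1$. In both cases $T=[2,r-1]$.

\emph{Type $A_r$, $r\geqslant4$.} The $r+1$ coordinates of $\mu$ are divided by $I$ into at least two decreasing blocks, and $\mu'$ lists these blocks in reverse order. Let $A_i$ and $A_i'$ be the sets of the first $i$ entries in the two orders. If $i\in S^+$, then $A_i$ is a set of $i$ largest entries. If $i$ is a tie, so is $A_i'$, and the entries in the symmetric difference equal $\tau_i:=\lambda_i=\lambda_{i+1}$. There are three cases.

Suppose $\lambda_{r+1}<\tau_j<\lambda_1$ for some tie $j$. Then the maximal and minimal entries lie in one block, and all entries outside it equal $\tau_j$. If this block were first, a tie $i$ would satisfy $\mu_i=\tau_j>\mu_{i+1}$. If it were last, a tie would satisfy $\mu_i>\tau_j=\mu_{i+1}$. Either way there would be only one tie. So the first and last entries of $\mu$ equal $\tau_j$. Every $i\in S^+$ then lies inside the block, with $\mu_i\geqslant\tau_j\geqslant\mu_{i+1}$ and $\mu_i>\mu_{i+1}$. Hence $|S^+|\leqslant2$.

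Suppose both $\lambda_1$ and $\lambda_{r+1}$ occur as $\tau_j$ for ties $j$. Then the first and the last block each contain a maximal and a minimal entry. For $i\in S^+$, either $A_i$ is the set of maximal entries of the first block, or its complement is the set of minimal entries of the last. Again $|S^+|\leqslant2$.

Up to symmetry, it remains to treat the case that $\tau_j=\lambda_1$ for all ties. The smaller of two ties, say $b$, has $\mu_1=\dots=\mu_{b+1}=\lambda_1$, so $b\notin I$. As $\chi_b(\mu)>0$, the corresponding element of $\Xi$ is a multiple of $\chi_b+\chi_{r+1-b}$. So the last $b$ entries equal $\lambda_1$ too, and $b<(r+1)/2$. Consequently $A_i$ consists of maximal entries for every $i\in S^+$. Thus $S^+$ consists of such block boundaries $b_1,\dots,b_k$ and at most one further root. Up to scale, the matrix of the forms $\chi_{b_i}+\chi_{r+1-b_i}$ on the coweights numbered $b_j$ is $(\min(b_i,b_j))$. It is invertible, so the dimension is at most one.
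\end{proof}

\begin{proof}[End of the proof of Proposition \ref{P:weak}]
Let $S^+(g)$ be the set of $\alpha$ such that $(\omega_\alpha(g)-y_\alpha(g))/n$ is tiny, and either $\alpha\notin I$, or $\alpha$ is special and $\alpha(\mu(g))/n$ is not tiny. Put $S^-(g)=\iota S^+(g^{-1})$. Let $\mathcal X^\pm\subset\fa$ be the subspace annihilated by $\Xi$, by $\iota\Xi$ and by $\Delta\smallsetminus S^\pm(g)$.

By Lemma \ref{L:regular} and Proposition \ref{P:select}(b), a piece $v$ which starts at a regular time has $r_\alpha(v)\leqslant n^{o(1)}$ for $\alpha\notin S^+(g)$. If it ends at a regular time, the same holds for $\alpha\notin S^-(g)$.

Divide the regular times into $k\sim\sqrt n$ consecutive groups of size $\lfloor\sqrt n\rfloor$, and cut $g$ at one time from each group. There are $n^{k/2-o(k)}$ ways to do so. The first and last pieces have volume $n^{O(1)}$, and we ignore them. If $\mathcal X^+\cap\mathcal X^-=0$, all other pieces have volume $n^{o(1)}$, contradicting Proposition \ref{P:glue}.

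Otherwise $|S^+(g)\cap S^-(g)|\geqslant2$. Lemma \ref{L:roots} concerns only finitely many linear inequalities in $\mu$, so it remains true with coordinates in any ordered real vector space. Apply it to $\mu(g)/n$ and $\mu(g^{-1})/n$ modulo tiny numbers. These are nonzero because $S^+(g)\neq\emptyset$. The sets $S^\pm$ of the lemma contain $S^\pm(g)$, because $y_\alpha(g)/n\leqslant\chi_\alpha(\lambda)\leqslant\omega_\alpha(g)/n$. So $\mathcal X^+=\mathcal X^-$ is a line. Pick $\alpha\in S^+(g)$ not vanishing on it. Then
\begin{equation}\label{E:line}
\vol(v)\leqslant n^{o(1)}(1+r_\alpha(v))\quad\text{if at least one end of $v$ is regular.}
\end{equation}

Let $v=g[s,t]$ be one of the pieces. Put $f(r)=(q_\alpha-y_\alpha)(g[r,t])$. This function vanishes at $t$ and changes by $O(1)$ at each step. Expanding the product of the generators as block triangular matrices with respect to the spaces $Y_\alpha$ gives
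$$
\omega_\alpha(g[r,t])\leqslant\max_{r\leqslant r'\leqslant t}\big(y_\alpha(g[r,r'])+q_\alpha(g[r',t])\big)+O(\log n).
$$
The weight $\chi_\alpha$ is a combination of a character of the Levi quotient and special roots. So $y_\alpha$ is additive up to a small error, and
\begin{equation}\label{E:ladder}
(\omega_\alpha-y_\alpha)(g[r,t])\leqslant\max_{[r,t]}f+n^{o(1)}.
\end{equation}
Call $r\in(s,t)$ a \emph{record} if $f(r)=\max_{[r,t]}f$.

If there are fewer than $n^{1/4}$ records, then $\max_{[s,t]}f=O(n^{1/4})$. By duality, $q_{\iota\alpha}(v^{-1})$ is the logarithm of the norm of $v$ on the image of $V_\alpha$ under the nilradical of $P_t$. This image contains $Y_{\alpha,t}$. So $r_\alpha(v)\leqslant\omega_\alpha(v)-y_\alpha(v)$, and $\vol(v)\leqslant n^{1/4+o(1)}$ by \eqref{E:line} and \eqref{E:ladder}.

If there are at least $n^{1/4}$ records, cut $v$ once more, at any record $r$. By \eqref{E:ladder}, $(\omega_\alpha-q_\alpha)(g[r,t])\leqslant n^{o(1)}$. So \eqref{E:line} gives $\vol(g[r,t])\leqslant n^{o(1)}$ and $\vol(g[s,r])\leqslant n^{o(1)}|v|$.

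In both cases $v$ contributes a factor of at least $n^{1/4-o(1)}/(\sqrt n+|v|)$ to the sum over subdivisions. The lengths add up to at most $n$, so the product of these factors is at least $n^{-k/4-o(k)}$. Each subdivision arises in at most $4^k$ ways. The sum over subdivisions with between $k$ and $2k+1$ pieces is therefore at least $n^{k/4-o(k)}$. This contradicts Proposition \ref{P:glue}.
\end{proof}

\step{Exponential decay.}
Let $V$ be a nontrivial rational representation of $\G$, irreducible over $\Q$. It has finite kernel. Let $V_1,\dots,V_j$ be its distinct real irreducible constituents. For nonzero vectors $\xi_i\in V_i$ put $N(g)=\prod_i\|g\xi_i\|/\|\xi_i\|$. We claim that, for some $\delta>0$ and uniformly in the $\xi_i$,
\begin{equation}\label{E:grow}
|\{g\in S_n\mid N(g)\leqslant1\}|=O(e^{(h-\delta)n}).
\end{equation}

Let $m$ be a large standard integer, and cut $u\in S_m$ as $u_1u_2$ with $|u_2|=\lfloor\sqrt m\rfloor$. By discreteness there is $a>0$ such that $\prod\|u_1\|_{V_i}\geqslant e^{2am}$ for all but $e^{hm/2}$ elements $u_1$. Let $\phi_i$ be top singular covectors of $u_1$. Apply Lemma \ref{L:align}(d) and Proposition \ref{P:weak} to the polynomial $u_2\mapsto\prod\phi_i(u_2\xi_i)/\|\xi_i\|$, whose norm is bounded below. We get $N(u)\geqslant e^{am}$ for all but $\exp(hm-e^{(\log m)^{c}})$ elements $u$, with a new $c>0$. With $s=(\log m)^2/m$ and $m$ large,
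$$
e^{-hm}\sum_{u\in S_m}N(u)^{-s}\leqslant m^{O(1)}e^{-a\log^2m}+\exp\big(O(\log^2m)-e^{(\log m)^c}\big)\leqslant\tfrac12 .
$$
This holds for all choices of the $\xi_i$, so it can be iterated along geodesics. That proves \eqref{E:grow}.

Suppose now that Theorem \ref{T:main} fails. Redefine ``small'' to mean $o(n)$. Lemma \ref{L:greedy} and $(*)$ are unaffected, so there is a random word with $X(g)\neq\G$. Take one of minimal dimension. Its two halves are random and lie on proper subvarieties, so the argument of Lemma \ref{L:homog} gives $X(g)=Hg$ with $0<\dim H<\dim\G$. The primitive Pl\"ucker vector $\xi$ of $\fh$ is not fixed by $\G$, and both $\xi$ and $g^{-1}\xi$ have complexity $o(n)$. Project $\xi$ to a nontrivial $\Q$-irreducible summand $V$ in which it is nonzero, and further to nonzero vectors $\xi_i\in V_i$. Either $N(g^{-1})\leqslant1$ for the vectors $\xi_i$, or $N(g)\leqslant1$ for the vectors $g^{-1}\xi_i$. By \eqref{E:grow}, $K(g)\leqslant(h-\delta)n+o(n)$. This contradiction proves Theorem \ref{T:main}.\hfill$\Box$

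\step{Proof of Corollary \ref{C:main}.}
By Margulis' arithmeticity theorem \cite{Mar}, $\Gamma$ is an arithmetic subgroup of an adjoint $\Q$-simple group $\G$. The given Lie group is the only noncompact factor of $\G(\R)^\circ$. If there is also a compact factor, $\G$ is anisotropic. The group $\Gamma$ preserves a lattice in the Lie algebra, and it is Zariski dense by Borel's theorem. A subset which is not Zariski dense in one factor is not Zariski dense in $\G$. So Theorem \ref{T:main} applies.\hfill$\Box$

\begin{remark}
The proof does not cover non-uniform irreducible lattices in products, such as Hilbert modular groups. Lemma \ref{L:roots} fails for reducible root systems.
\end{remark}

\section{Pseudo-Anosovs from generic symplectic matrices}\label{S:pA}

In this section $\Sigma$ is a closed oriented surface of genus $g\geqslant2$. We let $\Gamma$ be a finitely generated Zariski dense subgroup of $\Sp_{2g}(\Z)$, for instance the whole group, with any finite generating set.

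\begin{theorem}\label{T:pA}
For all $A\in\Gamma$ outside an exponentially negligible set, the characteristic polynomial of $A$ is irreducible, and every mapping class acting on $H_1(\Sigma;\Z)$ by $A$ is pseudo-Anosov.
\end{theorem}

Matrices with reducible characteristic polynomial are Zariski dense in $\Sp_{2g}$, so a sieve is needed. Theorem \ref{T:main} provides the input for the method of Bourgain and Gamburd \cite{BG}. Write $G_p=\Sp_{2g}(\FF_p)$. We use the following results, for large primes $p$.
\begin{enumerate}
\item[(i)] A proper subgroup of $G_p$ lies in a hypersurface of bounded degree \cite{LP}.
\item[(ii)] If a symmetric generating set of $G_p$ contains $1$ and has at least $p^\delta$ elements, then a power of it, bounded in terms of $\delta$, equals $G_p$ \cite{BGT,PS}.
\item[(iii)] Nontrivial complex representations of $G_p$ have dimension at least $(p-1)/2$ \cite{LS}.
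\item[(iv)] If a symmetric probability measure $\nu$ on a finite group has $\|\nu*\nu\|_2\geqslant\|\nu\|_2/M$ with $M\geqslant2$, then some $M^{O(1)}$-approximate subgroup $Q$ has $|Q|\leqslant M^{O(1)}\|\nu\|_2^{-2}$ and $\nu(xQ)\geqslant M^{-O(1)}$ for some $x$ \cite{BG,Tao}.
\item[(v)] A proportion of $G_p$ bounded away from zero has irreducible characteristic polynomial \cite{Cha}.
\end{enumerate}

\begin{proof}
Let $L=e^{C\ell}$, with $C$ a large constant, and let $p\neq p'$ be primes in $[L,2L]$. Let $\nu_0$ be the image in $G_p\times G_{p'}$ of the uniform measure on $S_\ell$. Points of $S_\ell$ which lie on a hypersurface of bounded degree modulo $p$ lie on one over $\Q$, since the relevant determinants are smaller than $p$. By (i) and Theorem \ref{T:main}, each coset of a proper subgroup of $G_p$ or $G_{p'}$ has mass at most $L^{-\delta}$ under the projection of $\nu_0$, for some $\delta>0$. The same holds for every convolution power $\nu$ of $\nu_0$.

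Suppose that $\|\nu*\nu\|_2\geqslant L^{-\eta}\|\nu\|_2$ for a small fixed $\eta$, and take $Q$ from (iv). Both projections of $Q$ generate and have at least $L^{\delta/2}$ elements. So a bounded power $Q^c$ surjects onto both factors, by (ii). The set $Q^{3c}$ contains a noncentral element of $G_p\times1$, since otherwise $Q^c$ would define a homomorphism of $G_{p'}$ onto $G_p/\{\pm1\}$. Hence $Q^{5c}$ contains a noncentral conjugacy class of $G_p\times 1$. By (ii) and (iii), a bounded power of $Q$ is everything. Thus $\|\nu\|_2^2\leqslant L^{O(\eta)}/|G_p\times G_{p'}|$.

This bound is therefore reached after boundedly many squarings of $\nu_0$. By (iii), the nontrivial eigenvalues of convolution by $\nu$ are then at most $L^{-1/4}$ in absolute value. So for some $k$ independent of $\ell$, $p$ and $p'$, the measure $\nu_0^{*k}$ is within $L^{-1}$ of uniform in total variation.

Take a product of $k$ independent uniform elements of $S_\ell$, times any fixed element of $\Gamma$. By (v) and Chebyshev's inequality, its characteristic polynomial is reducible modulo all primes in $[L,2L]$ with probability $O(L^{-1}\log L)$. Put $\ell=\lfloor n/k\rfloor$. Every element of $S_n$ is such a product, with last factor in $B_k$, and $|S_\ell|^k\leqslant n^{O(1)}e^{hn}$. So the matrices with reducible characteristic polynomial are exponentially negligible.

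By the Casson--Bleiler criterion \cite[Lemma 5.1]{CB}, a mapping class is pseudo-Anosov if its characteristic polynomial on homology is irreducible, not cyclotomic, and not a polynomial in $t^j$ for any $j>1$. The last two conditions hold when the trace exceeds $2g$ in absolute value. The other matrices lie on a proper subvariety, so Theorem \ref{T:main} finishes the proof.
\end{proof}

\end{document}
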